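\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\DeclareMathOperator{\rk}{rk}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}{Corollary}
\newtheorem{iprop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{iques}{Question}

\begin{document}
\title[Submanifolds of codimension two]{Minimal middle homology of submanifolds of codimension two}
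\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ges3$ and every degree $d$, we determine the smallest middle homology of a closed oriented $C^{\infty}$ submanifold of the complex projective space $\PP^{n+1}$ homologous to a hypersurface of degree $d$. It differs by one from a Hodge signature of a Fermat hypersurface, so the lower bounds given by the $G$-signature theorem are sharp. When $n$ and $d$ are odd, the answer depends on the largest prime power dividing $d$, and it can be smaller than the minimum among taut submanifolds, which we also determine. More generally, for any non-zero class of codimension two in a closed simply connected manifold of dimension $2n+2$, we compute the minimum among submanifolds satisfying the Lefschetz theorem in terms of the $L$-class, unless the signature bound is below an explicit constant depending only on the ambient manifold.
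\end{abstract}
\maketitle

\section*{Introduction}
Let $V_d\subset\PP^{n+1}$ be a smooth complex hypersurface of degree $d$. A question associated with Thom asks whether $V_d$ has the smallest middle homology among the $C^{\infty}$ submanifolds in its homology class. For $n=1$ it does, by Kronheimer and Mrowka \cite{KrM}. In higher dimensions Thomas and Wood \cite{TW} obtained lower bounds from the $G$-signature theorem. Freedman \cite{Fr} showed that the answer is negative for odd $n\ges3$, by constructing, for suitable large degrees, submanifolds which come close to these bounds. Ruberman, Slapar and Strle \cite{RSS} showed that it is negative for $n=2$ and $d\ges5$. This leaves the following problem.

\begin{iques}\label{Q1}
What is the smallest middle homology of a submanifold homologous to $V_d\,$?
\end{iques}

We answer it for all $n\ges3$ and all $d$. Submanifolds are always closed, oriented, $C^{\infty}$, and of real codimension two. In order to take torsion into account, we measure the middle homology by
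\[
\beta_n(K):=\max_{p\ {\rm prime}}\dim H_n(K;\F_p).
\]
This is the Betti number $b_n(K)$ if the homology of $K$ is torsion-free. The \emph{exterior} $E$ of $K\subset M^{2n+2}$ is the complement of an open tubular neighborhood. We call $K$ a \emph{Lefschetz} submanifold if $(M,K)$ is $n$-connected, and \emph{taut} if $(E,\dd E)$ is $n$-connected. Taut submanifolds are Lefschetz. Smooth ample divisors are taut by Morse theory \cite{Bo}.

For $d\ges2$, define integers $s_j$ by
\begin{equation}\label{1}
(u+u^2+\cdots+u^{d-1})^{n+2}\equiv\sum_{j=0}^{d-1}s_ju^j\mod(u^d+1).
\end{equation}
They are Hodge signatures of Fermat hypersurfaces, see Section~\ref{S2}. Put $j_d:=d/2$ if $d$ is even. If $d$ is odd, put $j_d:=d(q-1)/(2q)$, where $q$ is the largest prime power dividing $d$.

\begin{ithm}\label{T1}
Assume $n\ges3$ and $d\ges2$. The minimum of $\beta_n(K)$ over all submanifolds $K\subset\PP^{n+1}$ homologous to $V_d$ is
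\begin{equation}\label{2}
|s_0|+1\quad\text{if $n$ is even,}\qquad|s_{j_d}|-1\quad\text{if $n$ is odd.}
\end{equation}
The minimum over the taut ones is given by \eqref{2} with $j_d$ replaced by $\lfloor d/2\rfloor$. Each minimum is attained by a Lefschetz submanifold $K$ with torsion-free homology such that $V_d$ is diffeomorphic to $K\,\#\,k(S^n\times S^n)$ for some $k\ges0$.
\end{ithm}

\begin{icor}\label{C1}
For $n\ges3$, the hypersurface $V_d$ minimizes $\beta_n$ in its homology class if and only if $d\les2$. The same holds among taut submanifolds.
\end{icor}

For $n=3$ the two minima are
\begin{equation}\label{3}
\tfrac1{24}(d^2-r^2)(5d^2-r^2-20),
\end{equation}
where $r=d-2j_d$ and $r=d-2\lfloor d/2\rfloor$ respectively. For $d=3,4,5$ this gives $8,40,104$, while $b_3(V_d)=10,60,204$. For $d=15$ the minimum is $9864$ and the taut minimum is $10304$, so no minimizing submanifold is taut.

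Theorem~\ref{T1} comes from a general result. From now on $M$ is a closed oriented simply connected $C^{\infty}$ manifold of dimension $2n+2$ with $n\ges3$, and $x\in H^2(M;\Z)$ is $d$ times a primitive class, with $d\ges1$. Using the $L$-class of $M$, set
\begin{equation}\label{4}
\si_0:=\int_M\tanh(x)\,L(M),\qquad\si_j:=\int_M\frac{e^{(1-2j/d)x}}{\cosh x}\,L(M)\quad(0<j<d).
\end{equation}
Let $Q_x$ be the form $(y,y')\mapsto\int_Myy'x$ on $H^n(M;\R)$, and let $\si(Q_x)$ be its signature (zero for odd $n$). Put
\[
\tau_0:=|\si_0-\si(Q_x)|-\rk Q_x,\qquad\tau_j:=|\si_j|-b_{n+1}(M)\quad(0<j<d).
\]
Let $J$ consist of $0$ and of those $0<j<d$ for which $e^{2\pi ij/d}$ has prime power order. Define
\[
B:=2b_n(M)+\max_{j\in J}\tau_j,\qquad B^{\rm t}:=2b_n(M)+\max_{0\les j<d}\tau_j.
\]

\begin{ithm}\label{T2}
Let $b$ be the minimum of $b_n(K)$ over the Lefschetz submanifolds $K\subset M$ dual to $x$. Then
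\[
B\les b\les\max\{B,\,2\beta_n(M)+4\},
\]
and $b=B$ if $B\ges2\beta_n(M)+3$. In the latter case every taut submanifold dual to $x$ is diffeomorphic to the connected sum of a minimizing one with copies of $S^n\times S^n$. The same assertions hold for the minimum over taut submanifolds, with $B^{\rm t}$ in place of $B$.
\end{ithm}

The constant $\beta_n(M)$ does not depend on $x$. The lower bounds are essentially those of \cite{TW}; the new assertion is that they are attained. For locally flat surfaces with cyclic knot group in $4$-manifolds, an analogous sharpness theorem is due to Lee and Wilczy\'nski \cite{LW}.

We treat the two minima together. Let $\La:=\Z[t]/(t^d-1)$, with the involution $\bar t=t^{-1}$. Let $\phi\in\La$ be the product of the cyclotomic polynomials $\Phi_k(t)$ over the divisors $k>1$ of $d$ which are not prime powers, and put $\theta:=\phi\bar\phi$. Then $\theta(1)=1$. Throughout the paper,
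\begin{equation}\label{5}
(R,B_R)=(\La,B^{\rm t})\qquad\text{or}\qquad(R,B_R)=(\La[\theta^{-1}],B).
\end{equation}
Any $\La$-module gives a local system on $E$, see Section~\ref{S1}. We say that $K$ is \emph{$R$-taut} if $(E,\dd E)$ is $(n-1)$-connected and $H_n(E,\dd E;R)=0$.

\begin{iprop}\label{P1}
Let $K$ be an $R$-taut submanifold dual to $x$. If $b_n(K)>B_R$ and $b_n(K)\ges2\beta_n(M)+5$, there is an $R$-taut submanifold $K'$ dual to $x$ with $K\cong K'\,\#\,(S^n\times S^n)$.
\end{iprop}

We obtain $K'$ by surgery along an $(n+1)$-disc in the exterior. Such surgeries and their hermitian obstructions were studied by Matsumoto \cite{Ma} and Freedman \cite{Fr}. The use of elements of augmentation one comes from homology surgery \cite{CS}. Arithmetic over cyclic group rings is used for the four-dimensional problem in \cite{HK}, \cite{LW}. Here we fix the boundary of the disc first, so that the obstruction becomes one inhomogeneous quadratic equation over $R$. We solve it by an elementary form of strong approximation. This needs only that the forms at the archimedean places be indefinite, so the surgeries can be continued until one of these forms is definite.

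\tableofcontents
\numberwithin{equation}{section}

\section{Signatures of cyclic coverings}\label{S1}
Let $K$ be any submanifold dual to $x$, and let $\mathcal L$ be the complex line bundle with first Chern class $x/d$. Then $K$ is the transversal zero locus of a section of $\mathcal L^{\otimes d}$. The $d$-th roots of this section form a cyclic covering $\widetilde M\to M$ branched along $K$. Its restriction to $E$ turns every $\La$-module into a local system on which a meridian acts by $t$. For a $\La$-algebra $k$, we write $\bar k$ for the conjugate algebra. We write $\C_\zeta$ for $\C$ with $t=\zeta$.

Let $k$ be a field over $\La$ in which $t\ne1$. The fibers of $\dd E\to K$ have no homology with coefficients in $k$, so $H_*(\dd E;k)=0$. With Poincar\'e duality this gives
\begin{equation}\label{1.1}
H_i(E;k)=H_i(E,\dd E;k)=H_{2n+2-i}(E;\bar k)^{\vee}.
\end{equation}
For $\zeta\ne1$, the space $H_{n+1}(E;\C_\zeta)$ is an eigenspace of $H_{n+1}(\widetilde M;\C)$, and its intersection form is non-degenerate. When we speak of the signature or the indefiniteness of a skew-hermitian form, we first multiply it by $\sqrt{-1}$. The signature and $G$-signature theorems give the following.

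\begin{thm}[\cite{AS}, \cite{Hz}, \cite{TW}]\label{T1.1}
The signature of $K$ is $\si_0$. For $\zeta=e^{2\pi ij/d}$ with $0<j<d$, the signature of $H_{n+1}(E;\C_\zeta)$ is $\pm\si_j$.
\end{thm}

If $\zeta\ne1$ has order a power of a prime $p$, then $\Z[\zeta]/(1-\zeta)=\F_p$. Semicontinuity for the chain complex of $(E,\dd E)$ over $\Z[\zeta]$, together with excision, shows that
\begin{equation}\label{1.2}
\dim H_i(E,\dd E;\C_\zeta)\les\dim H_i(M,K;\F_p).
\end{equation}

\begin{lem}\label{L1.2}
Let $K$ be a Lefschetz submanifold dual to $x$.

{\rm(a)} The intersection form on the kernel of $H_n(K;\R)\to H_n(M;\R)$ has rank $b_n(K)-2b_n(M)+\rk Q_x$ and signature $\si_0-\si(Q_x)$.

{\rm(b)} Let $k$ be a field over $\La$ with $t\ne1$. If $H_i(E,\dd E;k)$ and $H_i(E,\dd E;\bar k)$ vanish for $i\les n$, then
\[
\dim H_{n+1}(E;k)=b_n(K)-2b_n(M)+b_{n+1}(M).
\]
\end{lem}

\begin{proof}
By duality on $K$, the kernel in (a) is the orthogonal complement of $H^n(M;\R)\subset H^n(K;\R)$. The form on the latter subspace is $Q_x$. The two subspaces have the same radical, and their signatures add up to that of $K$. This gives (a).

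In (b) the homology of $E$ is concentrated in degree $n+1$ by \eqref{1.1}, so its dimension is $(-1)^{n+1}(\chi(M)-\chi(K))$. The formula follows from duality and the equalities $b_i(K)=b_i(M)$ for $i<n$.
\end{proof}

\begin{lem}\label{L1.3}
Assume that $K$ is Lefschetz and $j\in J$, or that $K$ is taut and $0\les j<d$. Then $b_n(K)-2b_n(M)-\tau_j$ is a non-negative even integer. If it is positive, the form of Lemma~{\rm\ref{L1.2}(a)} $($for $j=0)$, or the form on $H_{n+1}(E;\C_\zeta)$ with $\zeta=e^{2\pi ij/d}$ $($for $j\ne0)$, is indefinite.
\end{lem}

\begin{proof}
For $j\ne0$, the hypothesis of Lemma~\ref{L1.2}(b) holds for $\C_\zeta$, by \eqref{1.2} or by tautness. So in every case the integer is the rank of the form minus the absolute value of its signature.
\end{proof}

\section{Hodge signatures of Fermat hypersurfaces}\label{S2}
In this section $M=\PP^{n+1}$, the class $x$ is dual to $V_d$ with $d\ges2$, and $m:=n+2$.

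\begin{lem}\label{L2.1}
We have $|\si_j|=|s_j|$ for $0<j<d$. If $n$ is even, then $|\si_0-1|=|s_0|$.
\end{lem}

\begin{proof}
Apply Theorem~\ref{T1.1} to the Fermat hypersurface $K=\{z_1^d+\cdots+z_m^d=0\}$. By \cite{Gr}, its primitive cohomology has a basis indexed by the $(a_1,\dots,a_m)\in\{1,\dots,d-1\}^m$ whose sum is a multiple $kd$ of $d$. Such a basis element has Hodge type $(n+1-k,k-1)$. By the Hodge--Riemann relations, the signature of the primitive part is $\pm s_0$ for even $n$, and the non-primitive part contributes $1$.

The covering $\widetilde M$ is the Fermat hypersurface with one more variable $z_0$. Its non-trivial eigenspaces are primitive, and are obtained by fixing $a_0=d-j$. This means that $a_1+\cdots+a_m=j+kd$ for some $k$, and the sign of the form again alternates with $k$.
\end{proof}

\begin{lem}\label{L2.2}
{\rm(a)} If $m$ is even, then $|s_j|<|s_0|$ for $0<j<d$, and
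\begin{equation}\label{2.1}
|s_0|=\frac1d\sum_{k=0}^{d-1}\cot^m\frac{(2k+1)\pi}{2d}\ges(d/2)^{m-1}.
\end{equation}

{\rm(b)} If $m$ is odd, then $s_{d-j}=s_j$ for $0<j<d$, the sequence $|s_j|$ is non-decreasing for $0\les j\les d/2$, and $|s_1|\ges(d/2)^{m-2}$.
\end{lem}

\begin{proof}
Put $g:=u+\cdots+u^{d-1}$. For any $m\ges1$, let $s_j^{(m)}$ be the coefficients of $g^m$ modulo $u^d+1$, extended to $j\in\Z$ by $s^{(m)}_{j+d}=-s^{(m)}_j$. At $u=e^{i\alpha}$ with $\alpha=(2k+1)\pi/d$ we have $g=i\cot(\alpha/2)$. For even $m$, Fourier inversion gives
\[
s_j^{(m)}=\frac{i^m}d\sum_\alpha\cot^m(\alpha/2)\cos(j\alpha).
\]
For $k=0$ and $k=d-1$ we have $|\cot(\alpha/2)|\ges d/2$, and $|\cos(j\alpha)|<1$ if $0<j<d$. This proves (a) for every even $m\ges2$.

Modulo $u^d+1$ we have $(1-u)g=1+u$ and $g(u^{-1})=-g(u)$. Therefore
\begin{equation}\label{2.2}
s_j^{(m+1)}-s_{j-1}^{(m+1)}=s_j^{(m)}+s_{j-1}^{(m)},\qquad s^{(m)}_{d-j}=(-1)^{m+1}s^{(m)}_j.
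\end{equation}
In particular $s_0^{(m)}=0$ for odd $m$. Suppose that $m$ is odd and that $s^{(m)}$ does not change sign on $[0,d]$, as is the case for $m=1$. Then $s^{(m+1)}$ is monotone on $[0,d]$ and antisymmetric about $d/2$, so it does not change sign on $[0,d/2]$. Hence $s^{(m+2)}$ is monotone on $[0,d/2]$. It vanishes at $0$ and is symmetric about $d/2$, so it does not change sign on $[0,d]$. This proves the monotonicity by induction. Finally \eqref{2.2} gives $|s_1^{(m+2)}|\ges|s_0^{(m+1)}|$, and we apply \eqref{2.1}.
\end{proof}

\section{Quadratic equations over group rings}\label{S3}
Let $R$ be as in \eqref{5}, for any $d\ges1$. It is torsion-free, and $R\otimes\Q$ is a product of cyclotomic fields. Its $p$-adic completion $R_p$ is a product of some of the local factors of $\La\otimes\Z_p$. Fix $\ep=\pm1$, and put $\Ga:=\{z-\ep\bar z\mid z\in R\}$. We use the same letter for the corresponding subgroup of any ring with involution.

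Let $P$ be a free $R$-module of finite rank, and let $\psi$ be a sesquilinear form on $P$, linear in the second variable. Let $\ell:P\to R$ be linear, and $c\in R$. Put
\begin{gather*}
\la(w,w'):=\psi(w,w')+\ep\,\overline{\psi(w',w)},\\
F(w):=\psi(w,w)+\ell(w)+c,\qquad\ell_w:=\ell+\la(w,\cdot\,).
\end{gather*}
Then
\begin{equation}\label{3.1}
F(w+v)\equiv F(w)+\ell_w(v)+\psi(v,v)\mod\Ga.
\end{equation}
We call $w$ a \emph{regular solution} if $F(w)\in\Ga$ and $\ell_w$ is surjective. We call $e$ \emph{isotropic} if $\psi(e,e)\in\Ga$. In that case $\la(e,e)=0$, and for every scalar $h$,
\begin{equation}\label{3.2}
F(w+eh)\equiv F(w)+\ell_w(e)h\mod\Ga,\qquad\ell_{w+eh}(e)=\ell_w(e).
\end{equation}
The rank of $\la$ modulo a prime ideal means the rank of a Gram matrix of generators over the residue field.

\begin{prop}\label{P3.1}
Let $I=R$ or $I=(1-t)R$. There is a regular solution in $P$ if the following conditions hold.
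\begin{itemize}
\item[(a)] Some $e_0\in P$ satisfies $\la(P,e_0)\subset I$, $\psi(e_0,e_0)\in\Ga+I$, and $\ell(e_0)\equiv\pm1$ modulo $I$. $($This is automatic if $I=R.)$
\item[(b)] The rank of $\la$ is at least $5$ modulo every prime ideal not containing $I$.
\item[(c)] The form $\la$ becomes indefinite under every homomorphism $R\to\C$ which does not vanish on $I$.
\end{itemize}
\end{prop}

We first solve the equation locally.

\begin{lem}\label{L3.2}
Let $P'\subset P$ be a submodule, $w_1\in P$, and $p$ a prime. Assume that every maximal ideal $\mm\ni p$ satisfies one of the following conditions.
\begin{itemize}
\item[(i)] The rank of $\la|_{P'}$ modulo $\mm$ is at least $3$.
\item[(ii)] We have $\bar\mm=\mm$, and some $e\in P'$ satisfies $\psi(e,e)\in\Ga+\mm$ and $\ell_{w_1}(e)\notin\mm$.
\end{itemize}
Then there is a regular solution over $R_p$ in $w_1+P'R_p$.
\end{lem}

\begin{proof}
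We may work over a factor $O$ of $R_p$ which is either local and stable by the involution, or a product of two local rings exchanged by it. Let $\mathfrak r$ be its radical, and $k:=O/\mathfrak r$.

In case (i) there is an isotropic $e\in P'\otimes k$ such that $\la(\,\cdot\,,e)$ maps $P'\otimes k$ onto $k$. Indeed, if $k$ is a field, then $k/\Ga$ has dimension at most one over the fixed field, and we apply Chevalley's theorem on a non-degenerate subspace of dimension at least $3$. If $k$ is a product of two fields, then $\la$ is a pairing of rank at least $3$ between two vector spaces, and we take a non-radical vector in each so that their pairing is zero.

So in both cases there are $w\in w_1+P'O$ and $e\in P'O$ such that $e$ is isotropic modulo $\mathfrak r$ and $\ell_w(e)$ is a unit. By \eqref{3.2} we may assume that $F(w)\in\Ga+\mathfrak r$. Suppose that $F(w)\equiv\delta$ modulo $\Ga$, with $\delta\in\mathfrak r^i$ and $i\ges1$. Choose $v\in P'O$ with $\ell_w(v)=1$. Then $F(w-v\delta)\in\Ga+\mathfrak r^{2i}$ by \eqref{3.1}, and $\ell_w$ is unchanged modulo $\mathfrak r$. Since $\Ga$ is closed in $O$, the iteration converges to a regular solution.
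\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3.1}]
If $I\ne R$, then $R/I=\Z$. We call the corresponding factor $\Q$ of $R\otimes\Q$ \emph{special}. All other factors are called \emph{ordinary}.

\emph{Step 1: an isotropic direction.} Over each ordinary factor $k$ there is a non-radical vector $e$ with $\la(e,e)=0$. This is clear if $k=\Q$ and $\ep=-1$. Otherwise $\la(w,w)$ is, up to a constant, a quadratic form of rank at least $5$ over the maximal real subfield of $k$. It is indefinite at every real place by (c), so the Hasse--Minkowski theorem \cite[\S66]{OM} applies. Over the special factor we take $e_0$. Clearing denominators and multiplying by $2$, we get an isotropic $e\in P$. Put
\[
a(w):=\ell_w(e),\qquad P':=\{v\in P\mid\la(v,e)=0\}.
\]
The affine function $a$ is non-constant on each ordinary factor, and is a non-zero constant on the special one. We have $e\in P'$, and $\la|_{P'}$ has rank at least $3$ on each ordinary factor.

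A non-zero element of a quotient of $R$ by a minimal prime lies in only finitely many maximal ideals. Apply this to $\ell(e)$ on the special factor, and to a minor of order $3$ on each ordinary factor. We get a finite set $S$ of primes such that the hypothesis of Lemma~\ref{L3.2} holds for $P'$, every $w_1\in P$, and every $p\notin S$.

\emph{Step 2: the primes in $S$.} Let $p\in S$. By (a), (b) and Lemma~\ref{L3.2}, applied to the whole of $P$, there is a regular solution $w_p$ over $R_p$. We may assume that $a(w_p)$ is invertible in $R_p[1/p]$, for the following reason.

Over $R_p[1/p]$, the condition $F\in\Ga$ reads $F+\ep\bar F=0$. The regular solutions over $R_p$ form an open subset of its solution set. Consider a minimal factor of $R_p[1/p]$ stable by the involution. If it lies over the special factor, there is nothing to prove. Otherwise the equation defines, over the fixed field, either a whole affine space or an absolutely irreducible quadric whose quadratic part has rank at least $5$. The point $w_p$ is smooth on it, so its $p$-adic neighborhoods are Zariski dense. This variety lies in no hyperplane. Hence a small perturbation makes every component of $a(w_p)$ non-zero.

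\emph{Step 3: fixing the value of $a$.} By the Chinese remainder theorem, choose $w_1\in P$ close to $w_p$ for all $p\in S$, and put $a_1:=a(w_1)$. Congruence classes are Zariski dense in $P\otimes\Q$, so we may assume that $a_1$ is invertible in $R\otimes\Q$. If the approximation is close enough, then for $p\in S$ we have
\[
w_1\equiv w_p\bmod p,\qquad a_1R_p=a(w_p)R_p,\qquad F(w_1)\in\Ga+pa_1R_p.
\]
By \eqref{3.2}, there is $h_p\in pR_p$ such that $w_1+eh_p$ is a regular solution over $R_p$. Together with Step 1, this shows that for \emph{every} prime $p$ there is a regular solution $w_1+v_p$ with $v_p\in P'R_p$. Write $F(w_1+v_p)=z_p-\ep\bar z_p$.

\emph{Step 4: the global solution.} The ring $R/a_1R$ is finite. Let $T$ be the set of primes dividing its order. Choose $v\in P'$ and $z\in R$ so close to $v_p$ and $z_p$ that, for all $p\in T$, we have $v\equiv v_p$ modulo $p$ and
\[
\delta:=F(w_1+v)-(z-\ep\bar z)\in pa_1R_p.
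\]
Then $\delta=a_1h$ with $h\in R$, and $h\in pR_p$ for $p\in T$. Put $w:=w_1+v-eh$. Since $a(w_1+v)=a_1$, we get $F(w)\in\Ga$ and $\ell_w(e)=a_1$ from \eqref{3.2}. Thus $\ell_w$ is surjective at the primes outside $T$. It is also surjective at each $p\in T$, because $w\equiv w_1+v_p$ modulo $p$.
\end{proof}

\section{Membranes and rim spheres}\label{S4}
We recall the facts we need from \cite[Theorem 5.2]{Wa}. Let $W$ be a connected oriented manifold of dimension $2r\ges6$, and put $\ep=(-1)^r$. The based regular homotopy classes of immersed $r$-spheres with trivial normal bundle form a $\Z[\pi_1W]$-module. It has an $\ep$-hermitian intersection form $\la$, and a self-intersection function $\mu$ with values in $\Z[\pi_1W]/\Ga$, such that
\begin{equation}\label{4.1}
\begin{gathered}
\mu(v+w)=\mu(v)+\mu(w)+\la(v,w),\qquad\mu(vh)=\bar h\mu(v)h,\\
\la(v,v)=\mu(v)+\ep\,\overline{\mu(v)}.
\end{gathered}
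\end{equation}
An immersion with $\mu=0$ is regularly homotopic to an embedding. The double point counts and the Whitney moves take place in the interior of $W$. So they apply equally to a properly immersed disc with fixed embedded framed boundary. For such a disc, $\la(v,v)$ is the intersection with a parallel copy, and adding a sphere means taking an interior connected sum.

Given finitely many such classes, let $\psi$ be the upper triangular matrix with representatives of $\mu$ on the diagonal and the values of $\la$ above it. On the free module which they index, we then have $\mu(v)=\psi(v,v)$ modulo $\Ga$, and $\la$ is related to $\psi$ as in Section~\ref{S3}.

In the rest of this section, $K$ is an $R$-taut submanifold dual to $x$.

\begin{lem}\label{L4.1}
The submanifold $K$ is simply connected and Lefschetz, and it is taut if $R=\La$. The group $\pi_1(\dd E)=\pi_1(E)$ is cyclic of order $d$, generated by a meridian. For every $R$-algebra $A$, the module $H_{n+1}(E,\dd E;A)$ is generated by the image of $\pi_{n+1}(E,\dd E)$.
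\end{lem}

\begin{proof}
The pair $(M,K)$ is $(n-1)$-connected, and $n-1\ges2$. So $K$ is simply connected and $H_2(K)\to H_2(M)$ is onto. The Euler class of $\dd E\to K$ therefore has divisibility $d$, which gives the fundamental groups. By the flatness of $R$ over $\La$, we have
\[
H_i(E,\dd E;A)=0\ \ (i\les n),\qquad H_{n+1}(E,\dd E;A)=H_{n+1}(E,\dd E;\La)\otimes_\La A.
\]
Since $\theta(1)=1$, we can take $A=\Z$. The Hurewicz theorem then gives the first assertion. Finally, for an $(n-1)$-connected pair of simply connected spaces, the Hurewicz map is onto in degree $n+1$. (This follows from the absolute case and \cite[Proposition 4.28]{Ha}.) We apply this to the universal covering of $(E,\dd E)$.
\end{proof}

Let $\varphi:S^n\times D^n\to K$ be an embedding. As $n\ges3$, the circle bundle $\dd E\to K$ has a trivialization over its image, unique up to homotopy. Choosing an arc $[-1,1]$ in the circle, we get an embedding $S^n\times D^n\times[-1,1]\to\dd E$. A \emph{membrane} for $\varphi$ is an immersion
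\[
f:D^{n+1}\times D^n\times[-1,1]\to E
\]
which extends this embedding, meets $\dd E$ only there, and is a product in a collar. We denote it by its core $D=f(D^{n+1}\times0\times0)$.

The stable tangent bundle of $K$ is the restriction of $TM-\mathcal L^{\otimes d}$. By \cite[Theorem 1.1]{Wa}, each $y\in\pi_{n+1}(M,K)$ therefore determines a regular homotopy class of immersions $S^n\times D^n\to K$, characterized by the condition that its stable framing extends over the disc $y$. This defines $\la$ and $\mu$ on $\pi_{n+1}(M,K)=H_{n+1}(M,K)$, over the ring $\Z$.

\begin{lem}\label{L4.2}
An embedding $\varphi$ in the class determined by some $y\in\pi_{n+1}(M,K)$ has a membrane.
\end{lem}

\begin{proof}
By Lemma~\ref{L4.1} with $A=\Z$, the class $y$ lifts to $\pi_{n+1}(E,\dd E)$. Since $\pi_n(\dd E)=\pi_n(K)$, we may take its boundary to be the lift of $\varphi(S^n\times0)$. The differential of $\varphi$, together with the radial and angular directions, frames $TM$ along this boundary. The framing extends stably over the disc, by the choice of $\varphi$ and the uniqueness of the trivialization of $\mathcal L^{\otimes d}$ over $S^n$. It extends unstably as well, since $\pi_n(O(2n+2))$ is in the stable range. The relative immersion theorem \cite{Hi} now gives $f$.
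\end{proof}

Let $\mathcal S$ be the $\La$-module of immersed $(n+1)$-spheres in $E$ with trivial normal bundle.

\begin{lem}\label{L4.3}
If $k$ is a field over $R$ with $t\ne1$, the classes of the elements of $\mathcal S$ span $H_{n+1}(E;k)$. Finitely many elements suffice for all $k$.
\end{lem}

\begin{proof}
Let $y\in\pi_{n+1}(E,\dd E)$. Join two oppositely oriented copies of $y$ by the cylinder obtained by rotating $\dd y$ once along the fibers of $\dd E$. The class of this sphere in $H_{n+1}(E,\dd E;\La)$ is $y(1-t)$, up to a unit. The rotation can be contracted in the tubular neighborhood of $K$, so the sphere is null-homotopic in $M$. Hence $TE$ is trivial over it, and it is homotopic to an immersion with trivial normal bundle. Now apply Lemma~\ref{L4.1} and \eqref{1.1}, letting $y$ run through finitely many generators of $H_{n+1}(E,\dd E;R)$.
\end{proof}

For a membrane, the same construction can be made with control of the double points.

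\begin{lem}\label{L4.4}
To a membrane $D$ one can attach a \emph{rim sphere} $e_D\in\mathcal S$ such that
\begin{equation}\label{4.2}
\begin{aligned}
\la(v,e_D)&=\la(v,D)(1-t)\quad\text{for $v\in\mathcal S$ and for $v=D$},\\
\mu(e_D)&=(1-\bar t)\,\mu(D)\,(1-t).
\end{aligned}
\end{equation}
If $D'$ is another membrane, the image of $\la(D,e_{D'})$ in $\La/(1-t)=\Z$ is, up to sign, the intersection number of the two boundary spheres in $K$.
\end{lem}

\begin{proof}
Take the parallel discs $f(D^{n+1}\times0\times\{\pm1\})$. Join their boundaries by the product of $S^n$ with the arc of the circle complementary to $[-1,1]$. Push the result into the interior of $E$ and round the corners. This sphere $e_D$ bounds an immersed ball in $M$, formed by $f(D^{n+1}\times0\times[-1,1])$ and the normal disc bundle of $K$ over $S^n$. So its normal bundle is trivial.

The cylinder is embedded, and its interior misses $D$ and the two parallel discs. With a suitable orientation and base path, these discs count as $D$ and $-Dt$. So \eqref{4.2} follows from the rules \eqref{4.1} for counting double points. Finally, with integer coefficients, $e_{D'}$ is homologous in $E$ to the inverse image in $\dd E$ of the boundary sphere of $D'$. This gives the last assertion.
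\end{proof}

\section{Proof of Proposition~\ref{P1}}\label{S5}
\emph{Step 1: a pair of spheres in $K$.} Consider the form $\la$ on $H_{n+1}(M,K)$. For a prime $p$, the image of this group in $H_n(K;\F_p)$ is the kernel of the map to $H_n(M;\F_p)$, since $(M,K)$ is $n$-connected. It has codimension at most $\beta_n(M)$. So the rank of $\la$ modulo $p$ is at least $b_n(K)-2\beta_n(M)\ges5$, and the same bound holds over $\Q$. The form is indefinite by Lemma~\ref{L1.3} with $j=0$.

Apply Proposition~\ref{P3.1} over the ring $\Z$, with $I=\Z$, $\ell=0$, $c=0$ and $\ep=(-1)^n$, to a free module mapping onto $H_{n+1}(M,K)$. We get classes $y,y'$ with $\mu(y)=0$ and $\la(y,y')=1$. After adding a multiple of $y$ to $y'$, we also have $\mu(y')=0$. By the Whitney trick, they are represented by embeddings $\varphi,\varphi':S^n\times D^n\to K$ whose cores meet transversally in one point. Lemma~\ref{L4.2} gives membranes $D,D'$ for them.

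\emph{Step 2: the equation over $R$.} Now put $\ep=(-1)^{n+1}$. Choose finitely many elements of $\mathcal S$, including $e_D$, $e_{D'}$ and those of Lemma~\ref{L4.3}. Let $P_\La$ be the free $\La$-module on them. We apply Proposition~\ref{P3.1} to $P=P_\La\otimes R$, with $I=(1-t)R$, $\ell=\la(D,\cdot\,)$, and $c$ a representative of $\mu(D)$. Thus $F(w)$ represents $\mu(D+w)$.

Condition (a) holds with $e_0=e_{D'}$ by Lemma~\ref{L4.4}. Let $k$ be a field over $R$ with $t\ne1$. By Lemma~\ref{L4.3}, the Gram matrix of $\la$ over $k$ is the matrix of the perfect pairing \eqref{1.1} on spanning sets. By Lemma~\ref{L1.2}(b), its rank is
\[
b_n(K)-2b_n(M)+b_{n+1}(M)\ges5.
\]
This is (b). The homomorphisms $R\to\C$ send $t$ to $e^{2\pi ij/d}$, where $j$ is arbitrary if $R=\La$, and $j\in J$ if $R=\La[\theta^{-1}]$. So (c) follows from Lemma~\ref{L1.3} and the inequality $b_n(K)>B_R$. We obtain $w\in P$ such that $\mu(D+w)=0$ in $R/\Ga$ and $\la(D+w,P)=R$.

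\emph{Step 3: clearing denominators.} We work in the module $D\La\oplus P_\La$, with $\la$ and $\mu$ extended by \eqref{4.1}. Multiplying $D+w$ by a sufficiently high power of $\theta$, we get an element
\[
v=D\theta^N+w',\qquad w'\in P_\La,
\]
such that $\mu(v)=0$ in $\La/\Ga$ and $\la(v,P_\La)$ generates the unit ideal of $R$. Put $\rho:=D(1-t)-e_D$. By \eqref{4.2}, this element is in the radical of $\la$. Moreover
\[
\mu(\rho)=\mu\bigl(D(1-t)\bigr)-\mu(e_D)=0.
\]
Since $\theta(1)=1$, we can write $\theta^N=1+(1-t)\eta$ with $\eta\in\La$. Then
\[
v-\rho\eta=D+(w'+e_D\eta)
\]
has the same two properties as $v$. It is represented by the connected sum of $D$ with an element of $\mathcal S$, which is again a membrane for $\varphi$. By the Whitney trick, and after shrinking the normal discs, we may therefore assume that
\begin{equation}\label{5.1}
\text{$D$ is embedded, and $\la(D,\mathcal S)$ generates the unit ideal of $R$.}
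\end{equation}

\emph{Step 4: the surgery.} Extend $f(D^{n+1}\times D^n\times0)$ radially to $K$. We get an embedded handle $D^{n+1}\times D^n\subset M$ which meets $K$ exactly in the image of $\varphi$. Let $Z$ be the union of $K$ and this handle, and let $K'\subset Z$ be the result of the surgery. It is homologous to $K$. The two framed spheres of Step 1 have a neighborhood in $K$ which is a punctured $S^n\times S^n$, and the surgery replaces it by a disc. Hence $K\cong K'\,\#\,(S^n\times S^n)$.

It remains to show that $K'$ is $R$-taut. Let $E'$ be its exterior. The space $Z$ collapses onto the union of $K$ with the core of the handle, and also onto the union of $K'$ with the cocore. The first description gives $H_i(M,Z)=0$ for $i\les n$. By the second, $H_*(Z,K')$ is $\Z$, concentrated in degree $n$. The boundary map $H_{n+1}(M,Z)\to H_n(Z,K')$ sends $y'$ to $\pm1$. Therefore
\begin{equation}\label{5.2}
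H_i(E',\dd E';\Z)=H_i(M,K')=0\qquad(i\les n).
\end{equation}

Up to homotopy, $M\setminus Z$ is obtained from $E$ by removing a proper disc of codimension $n+1$, and from $E'$ by removing one of codimension $n+2$. So $\pi_1(E')=\pi_1(E)$. Since $K'$ is simply connected, \eqref{5.2} shows as in Lemma~\ref{L4.1} that $\pi_1(\dd E')$ is cyclic of order $d$, generated by a meridian. Thus $\pi_1(\dd E')=\pi_1(E')$.

Let $k$ be a field over $\La$ with $t\ne1$. By \eqref{1.1} and the Thom isomorphism for the two discs,
\[
H_i(E',\dd E';k)=H_i(M\setminus Z;k)\qquad(i\les n),
\]
and this group is $H_i(E;k)=0$ for $i<n$. If $k$ is a field over $R$, there is also an exact sequence
\[
H_{n+1}(E;k)\to k\to H_n(M\setminus Z;k)\to H_n(E;k)=0.
\]
The first map is the intersection with $D$, which is onto by \eqref{5.1}.

Combining this with \eqref{5.2}, we see that the homology of $(E',\dd E')$ vanishes in degrees $<n$ over every residue field of $\La$, and in degrees $\les n$ over every residue field of $R$. By Nakayama's lemma, the same vanishing holds over $\La$ and over $R$ respectively. The Hurewicz theorem then shows that $K'$ is $R$-taut.\qed

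\section{Proof of Theorem~\ref{T2}}\label{S6}
By Lemma~\ref{L1.3}, the difference $b_n(K)-B$ is non-negative and even for every Lefschetz submanifold $K$ dual to $x$. The same holds for $b_n(K)-B^{\rm t}$ if $K$ is taut.

It is known that $x$ is dual to some taut submanifold \cite{KM}, \cite{Qu}, \cite{Fr}. Start from any such submanifold. It is $R$-taut for both choices of $R$. Apply Proposition~\ref{P1} as long as its hypotheses hold. Each application lowers $b_n$ by $2$. So we reach an $R$-taut submanifold $K$ with
\[
b_n(K)=B_R\qquad\text{or}\qquad b_n(K)\les2\beta_n(M)+4.
\]
By Lemma~\ref{L4.1}, it is Lefschetz, and it is taut if $R=\La$. If $B_R\ges2\beta_n(M)+3$, the second alternative implies the first, because $b_n(K)-B_R$ is non-negative and even. The connected sum decomposition is provided by Proposition~\ref{P1}.\qed

\begin{rem}\label{R6.1}
If $B_R\les2\beta_n(M)+2$, we only show that the minimum lies between $B_R$ and $2\beta_n(M)+4$. For projective spaces this case occurs only for $d\les2$, where the hypersurface itself is minimal. The hypothesis $n\ges3$ is needed for the Whitney trick in $K$, and we make no assertion for $n=2$.
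\end{rem}

\section{Proofs of Theorem~\ref{T1} and Corollary~\ref{C1}}\label{S7}
Let $K\subset\PP^{n+1}$ be an arbitrary submanifold homologous to $V_d$. Assume first that $n$ is even. The $(n/2)$-th power of the hyperplane class has square $d>0$ on $K$. By Theorem~\ref{T1.1} and Lemma~\ref{L2.1}, its orthogonal complement has signature $\pm s_0$. Hence $\beta_n(K)\ges|s_0|+1$.

Assume next that $n$ is odd. The root of unity $\zeta=e^{2\pi ij_d/d}$ has order a power of a prime $p$. By Theorem~\ref{T1.1}, Lemma~\ref{L2.1} and \eqref{1.2},
\[
|s_{j_d}|\les\dim H_{n+1}(\PP^{n+1},K;\F_p)\les\beta_n(K)+1.
\]
So \eqref{2} is a lower bound in both cases.

We now evaluate $B$ and $B^{\rm t}$. For even $n$ we have $b_n(M)=\beta_n(M)=1$, $b_{n+1}(M)=0$, and $\rk Q_x=\si(Q_x)=1$. Thus $\tau_0=|s_0|-1$, and $\tau_j=|s_j|$ for $j\ne0$. By Lemma~\ref{L2.2}(a),
\[
B=B^{\rm t}=|s_0|+1.
\]
For odd $n$ we have $\beta_n(M)=0$, $b_{n+1}(M)=1$, $\tau_0=0$, and $\tau_j=|s_j|-1$ for $j\ne0$. Among the elements of $J$, the integer $j_d$ is closest to $d/2$. By Lemma~\ref{L2.2}(b),
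\[
B=|s_{j_d}|-1,\qquad B^{\rm t}=|s_{\lfloor d/2\rfloor}|-1.
\]

If $d=2$, these numbers are $2$ for even $n$ and $0$ for odd $n$, and the quadric attains them. If $d\ges3$, Lemma~\ref{L2.2} shows that the integers $|s_j|$ appearing in these formulas are at least $(3/2)^3$, hence at least $4$. So $B^{\rm t}\ges B\ges2\beta_n(M)+3$, and Theorem~\ref{T2} applies to the taut submanifold $V_d$. A Lefschetz submanifold of $\PP^{n+1}$ has torsion-free homology in degrees $<n$, and therefore in all degrees by duality. So $\beta_n=b_n$ for it, and Theorem~\ref{T1} follows.

As for Corollary~\ref{C1}, the case $d=2$ has just been treated. The case $d=1$ is trivial for odd $n$, and for even $n$ it follows from the class of positive square used above. Let $d\ges3$. The exponents occurring on the left-hand side of \eqref{1} form an interval of $(n+2)(d-2)+1\ges2d$ integers. So every $s_j$ has contributions of both signs, and the forms in Lemma~\ref{L2.1} are indefinite. Hence $B\les B^{\rm t}<b_n(V_d)$.\qed

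\begin{rem}\label{R7.1}
By \eqref{4}, the number $\si_j$ for $0<j<d$ is the coefficient of $h^{n+1}$ in
\[
\frac{e^{(d-2j)h}}{\cosh(dh)}\Bigl(\frac h{\tanh h}\Bigr)^{n+2}.
\]
For $n=3$ the last factor is $1+\frac53h^2+h^4+\cdots$, which gives \eqref{3}.
\end{rem}

\end{document}
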